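# Eigenvalue ratios under a Ricci curvature bound: Funano's conjecture with the sharp constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Funano conjectured that, under nonnegative Ricci curvature, consecutive Laplace eigenvalues satisfy $\lambda_{k+1}\le C\lambda_k$ with a universal constant $C$. We prove this with the optimal constant $C=4$. We also prove that $\lambda_k\le C(k/l)^2\lambda_l$ for all $k\ge l\ge1$, with no dependence on the dimension. Both results hold on $\mathrm{RCD}(0,\infty)$ probability spaces and have versions for an arbitrary lower curvature bound. Finally, we answer the corresponding question for multi-way isoperimetric constants.

## 1. Introduction

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the Laplace eigenvalues of a closed connected weighted manifold with nonnegative Bakry–Émery Ricci curvature. Let

$$h_k=\inf\ \max_{0\le i\le k}\frac{\mu^+(A_i)}{\mu(A_i)}$$

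be its multi-way isoperimetric constants. Here $\mu^+$ is the lower outer Minkowski content, and the infimum runs over disjoint Borel sets $A_0,\dots,A_k$ of positive measure.

Funano asked whether $\lambda_{k+1}/\lambda_k$ and $h_{k+1}/h_k$ are bounded by universal constants [F2, Question 6.1]. He conjectured the eigenvalue bound for weighted compact Alexandrov spaces satisfying $\mathrm{CD}(0,\infty)$ [F3, Section 4]. The conjecture is restated for Neumann eigenvalues of convex domains in [F4].

### Previous results

- The conjecture is known for compact homogeneous manifolds (Li [Li], Cheng–Yang [CY]).
- Funano and Shioya [FS] proved the dimension-free bound $\lambda_k\le C_k\lambda_1$. Liu [Liu] improved it to $\lambda_k\le641k^2\lambda_1$, and also proved $h_k\le Ck\sqrt{\log(k+1)}\,h_1$.
- For convex domains in $\mathbb R^n$, Funano proved $\lambda_{k+1}\le Cn^4\lambda_k$ [F4] and, in 2026, $\lambda_k\le Cn^{10}(k/l)^2\lambda_l$ [F5].
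- Also in 2026, Tang and Zhang [TZ] proved the sharp bounds $\lambda_2\le4\lambda_1$ and $\lambda_3\le9\lambda_1$ for convex domains.

Outside the homogeneous case, the resulting bounds on $\lambda_{k+1}/\lambda_k$ grow with either the index or the dimension.

### New results

Throughout, $(X,d,\mu)$ is an $\mathrm{RCD}(K,\infty)$ space [AGS] that is not a point, and $\mu$ is a probability measure of full support. Examples include:

- closed connected weighted manifolds with $\mathrm{Ric}+\mathrm{Hess}\,V\ge K$;
- the weighted Alexandrov spaces of Funano's conjecture, with $K=0$;
- convex bodies with Neumann boundary conditions, and log-concave probability measures, with $K=0$.

If the spectrum is not discrete, $\lambda_k$ denotes the $k$-th min–max value. Put $K_-=\max(-K,0)$.

**Theorem A.** There is a universal constant $C$ such that, for all $k\ge l\ge1$,

$$\lambda_k\le C\Big(\frac kl\Big)^2(\lambda_l+K_-).$$

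For $K\ge0$ one can take $C=1.2\cdot10^8$.

Taking $k=l+1$ proves the conjecture. For consecutive eigenvalues we also find the best constant.

**Theorem B.** For every $k\ge1$,

$$\lambda_{k+1}\le\frac23\Big(4\lambda_k-K+\sqrt{(\lambda_k-K)(4\lambda_k-K)}\Big)\le4\lambda_k-\frac32K .$$

In particular, $\lambda_{k+1}\le4\lambda_k$ when $K=0$.

**Theorem C.** There is a universal constant $C$ such that every closed connected weighted manifold with nonnegative Bakry–Émery Ricci curvature satisfies

$$h_k\le C\,\frac kl\,h_l\qquad(k\ge l\ge1).$$

The circle shows that the powers of $k/l$ in Theorems A and C are optimal. The constant $4$ is attained in every dimension, by thin boxes ($k=1$) and thin flat tori ($k=2$). The first inequality of Theorem B is also an equality for the standard Gaussian measure on $\mathbb R^k$, where $K=\lambda_k=1$ and $\lambda_{k+1}=2$.

The constant in Theorem A is not optimized. We do not prove the conjectured sharp inequality $\lambda_k\le k^2\lambda_1$ for $k\ge4$, discussed in [TZ].

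### Method

The proof of Theorem A has a parallel in Funano's paper [F1] on concentration of maps. There a space is mapped to a target, the *screen*, which is cut into small balls. Concentration of real-valued functions prevents the mass from being shared among separated balls, so the mass must cluster.

We prove a similar statement: if $\lambda_k$ is large, a map to the screen must cluster (Lemmas 2 and 3). Our screen has dimension $l+1$, so we use a Gaussian partition of unity whose cost is independent of the dimension. We then show that the eigenfunction map cannot cluster. Localizing the eigenfunction map is also the strategy of Lee, Oveis Gharan and Trevisan [LOT].

Theorem C uses the screen $\mathbb R$ cut into intervals, in the spirit of [KLLOT], together with Ledoux's heat flow estimates.

The sharp constant in Theorem B needs a separate argument. It uses two relations for an eigenfunction $u$ that appear, for convex domains, in [TZ]. The proof of $\lambda_2\le4\lambda_1$ there makes a quadratic polynomial in $u$ orthogonal to all lower eigenfunctions, which restricts it to $k=1$. We instead read these relations as moment conditions on the spectral measure of $u^2$, and need no orthogonality.

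## 2. Preliminaries

Write $W=W^{1,2}(X)$, $\mathcal E(f,g)=\int\langle\nabla f,\nabla g\rangle\,d\mu$ and $\mathcal E(f)=\mathcal E(f,f)$. Let $L\ge0$ be the associated operator and $P_t=e^{-tL}$. The norm $\|\cdot\|$ is that of $L^2(\mu)$.

We use the standard calculus in $W$: the chain and Leibniz rules hold, $\nabla f=\nabla g$ a.e. on $\{f=g\}$, and only constants have zero energy. By truncation, $fg\in W$ whenever $f,g\in W$, $g$ is bounded and $f|\nabla g|\in L^2$.

Curvature enters Theorems A and B through the gradient estimate, proved in this generality by Savaré [Sa]:

$$|\nabla P_tf|\le e^{-Kt}P_t|\nabla f|\qquad(f\in W).\tag{1}$$

It gives $\mathcal E(P_tf)\le e^{-2Kt}\mathcal E(f)$, and hence $\lambda_1\ge K$.

The projection $\mathbf 1_{[0,\lambda_k)}(L)$ has rank at most $k$. Put $\lambda_\infty=\lim_k\lambda_k$. If $\lambda_l<\lambda_\infty$, then $\lambda_1,\dots,\lambda_l$ are positive eigenvalues. Rescaling the metric multiplies $K$ and all $\lambda_k$ by the same factor.

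**Lemma 1.** If $u\in D(L)$, then $|\nabla u|\in W$ and $\mathcal E(|\nabla u|)\le\|Lu\|^2-K\mathcal E(u)$.

*Proof.* Put $p=|\nabla u|$. By (1),

$$\frac{\|p\|^2-\|P_tp\|^2}{2t}\le\frac{\mathcal E(u)-e^{2Kt}\mathcal E(P_tu)}{2t}.$$

Let $t\downarrow0$ and apply the spectral theorem to both sides. ∎

## 3. Theorem A for nonnegative curvature

### 3.1. A large eigenvalue forces clustering

**Lemma 2.** Let $F=(F_j):X\to\ell^2$ satisfy $F_j\in W$ and $\sum_j(\|F_j\|^2+\mathcal E(F_j))<\infty$. If $\lambda_k>0$, then

$$\int|F|^2d\mu\le\Big(k\iint\langle F(x),F(y)\rangle^2\,d\mu(x)\,d\mu(y)\Big)^{1/2}+\frac1{\lambda_k}\sum_j\mathcal E(F_j).$$

*Proof.* Let $\Pi=\mathbf 1_{[0,\lambda_k)}(L)$. The operator $T=\sum_jF_j\otimes F_j$ has kernel $\langle F(x),F(y)\rangle$, and

$$\sum_j\|\Pi F_j\|^2=\operatorname{tr}(\Pi T)\le\sqrt k\,\|T\|_{\mathrm{HS}}.$$

Also $\|(1-\Pi)F_j\|^2\le\mathcal E(F_j)/\lambda_k$. Add these estimates. ∎

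The next lemma cuts the screen $\mathbb R^N\setminus\{0\}$ into smooth cells, of radius about $|v|/m$ near $v$.

**Lemma 3.** For $N,m\ge1$ there is a $C^1$ map $S:\mathbb R^N\setminus\{0\}\to\ell^2$ such that

$$\langle S(v),S(w)\rangle=\frac{2\langle v,w\rangle}{|v|^2+|w|^2+m^2|v-w|^2}.$$

Moreover, $|S(v)|=1$ and $|dS_v(\xi)|^2=(1+m^2)|\xi|^2/|v|^2$.

*Proof.* Identify $\ell^2$ with $L^2((0,\infty)\times\mathbb R^N;\mathbb R^N)$ and set

$$S(v)(t,z)=\sqrt2\,v\,e^{-t|v|^2}\Big(\frac{4tm^2}{\pi}\Big)^{N/4}e^{-2tm^2|v-z|^2}.$$

This depends smoothly on $v\neq0$. Integration in $z$ gives

$$\langle S(v),S(w)\rangle=2\langle v,w\rangle\int_0^\infty e^{-t(|v|^2+|w|^2+m^2|v-w|^2)}dt,$$

which is the stated kernel. Thus $|S|=1$ and

$$|S(v)-S(w)|^2=\frac{2(1+m^2)|v-w|^2}{|v|^2+|w|^2+m^2|v-w|^2}.$$

Letting $w\to v$ gives the derivative. ∎

### 3.2. The eigenfunction map does not cluster

**Proposition 4.** Let $\varphi_1,\dots,\varphi_l$ be orthonormal eigenfunctions with eigenvalues $\nu_i>0$. Suppose that $\nu_i+K_-\le\Lambda$ for all $i$, and put $\alpha=\frac1{l\Lambda}\sum_i\nu_i\in(0,1]$. Then for $k\ge l$,

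$$\lambda_k\le4.3\cdot10^6\,\alpha^{-3}(k/l)^2\Lambda .$$

*Proof.* We may assume that $\lambda_k>0$ and, by rescaling, that $\Lambda=1$. Put $\varphi_0=1$ and

$$\Phi=(\varphi_0,\dots,\varphi_l),\qquad\rho=|\Phi|\ge1,\qquad r=\Big(\sum_i|\nabla\varphi_i|^2\Big)^{1/2},\qquad E=\alpha l .$$

We have $|\nabla\rho|\le r$. By Lemma 1, $r\in W$, with $|\nabla r|^2\le\sum_i|\nabla|\nabla\varphi_i||^2$. Hence

$$\int\rho^2=l+1,\qquad\int r^2=E,\qquad\int|L\Phi|^2\le E,\qquad\mathcal E(r)\le\sum_i\nu_i(\nu_i-K)\le E.\tag{2}$$

We apply Lemma 2 to

$$F=a\,S(\Phi),\qquad a=\min(\rho,r),$$

where $S$ is given by Lemma 3 with $N=l+1$. The parameter $m\ge1$ is chosen at the end.

**Step 1: the energy of $F$.** Since $|S|=1$, the cross terms in the Leibniz rule cancel, and

$$\sum_j|\nabla F_j|^2=|\nabla a|^2+(1+m^2)\frac{a^2r^2}{\rho^2}\le|\nabla r|^2+(m^2+2)r^2 .$$

Therefore

$$\sum_j\mathcal E(F_j)\le(m^2+3)E.\tag{3}$$

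**Step 2: the mass of $F$.** Test $L\varphi_i$ against $a\varphi_i/\rho\in W$ and sum over $i$. This gives

$$\int J\le\int a|L\Phi|,\qquad J:=\langle\nabla a,\nabla\rho\rangle+\frac a\rho\big(r^2-|\nabla\rho|^2\big).$$

On $\{\rho\le r\}$ we have $a=\rho$, so $J=r^2$. On $\{r<\rho\}$ we have $a=r$, so $J\ge-a|\nabla r|$. In both cases $r^2\le J+a|\nabla r|+a^2$.

Integrating and using (2), we obtain $E\le2\sqrt E\,\|a\|+\|a\|^2$. Hence

$$\int|F|^2=\|a\|^2\ge(\sqrt2-1)^2E\ge E/6.\tag{4}$$

**Step 3: small cells carry little mass.** Fix $y\in X$, and put $w=\Phi(y)$ and $\delta=|w|/m$. Define functions of $x$ by

$$U=\langle\Phi,w\rangle,\qquad H=\big(\delta^2+|\Phi-w|^2\big)^{1/2}.$$

The functions

$$\psi_i=\frac{U^2}{\rho}\cdot\frac{\varphi_i-w_i}{H}$$

belong to $W$. Indeed, the first factor is a Lipschitz function of $\Phi$ bounded by $|w|^2\rho$. The second is bounded and has gradient at most $r/H$, and $\rho\le(m+1)H$.

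A direct computation gives

$$\sum_i\langle\nabla\psi_i,\nabla\varphi_i\rangle=\Big\langle\nabla\frac{U^2}\rho,\nabla H\Big\rangle+\frac{U^2}{\rho}\cdot\frac{r^2-|\nabla H|^2}{H}.$$

Since $|\nabla H|\le r|\Phi-w|/H$, we have $|\nabla H|\le r$ and $r^2-|\nabla H|^2\ge r^2\delta^2/H^2$. Testing $L\varphi_i$ against $\psi_i$ and summing therefore yields

$$\int\frac{U^2r^2\delta^2}{\rho H^3}\,d\mu(x)\le\int\Big(\frac{U^2|L\Phi|}{\rho}+\frac{2|U||\nabla U|\,r}{\rho}+\frac{U^2r^2}{\rho^2}\Big)d\mu(x).$$

Now integrate in $y$. Since $\varphi_0,\dots,\varphi_l$ are orthonormal,

$$\int U^2\,d\mu(y)=\rho(x)^2,\qquad\int|\nabla_xU|^2\,d\mu(y)=r(x)^2 .$$

By Cauchy–Schwarz and (2),

$$\iint\frac{U^2r^2\delta^2}{\rho H^3}\le\int\rho|L\Phi|+3\int r^2\le\sqrt{2lE}+3E\le\frac{9E}{2\sqrt\alpha}.\tag{5}$$

Here and in the next display, $r$ and $\rho$ are evaluated at $x$.

At the pair $(\Phi(x),\Phi(y))$, the denominator in Lemma 3 equals $\rho^2+m^2H^2$. We have $a(x)\le r(x)$ and $a(y)\le m\delta$. Using also $(s^2+t^2)^2\ge3st^3$ for $s,t\ge0$, we get

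$$\langle F(x),F(y)\rangle^2\le\frac{4U^2r^2m^2\delta^2}{(\rho^2+m^2H^2)^2}\le\frac4{3m}\cdot\frac{U^2r^2\delta^2}{\rho H^3}.$$

Thus (5) gives

$$\iint\langle F(x),F(y)\rangle^2\le\frac{6E}{m\sqrt\alpha}.\tag{6}$$

**Step 4: conclusion.** Insert (3), (4) and (6) into Lemma 2:

$$\frac E6\le\Big(\frac{6kE}{m\sqrt\alpha}\Big)^{1/2}+\frac{(m^2+3)E}{\lambda_k}.$$

Choose $m=486\,\alpha^{-3/2}k/l$. The first term on the right is then $E/9$. Hence $\lambda_k\le18(m^2+3)$, which implies the claim. ∎

**Proof of Theorem A for $K\ge0$.** We may assume that $\lambda_l<\lambda_k$, so that $\lambda_1,\dots,\lambda_l$ are positive eigenvalues. Choose $j\in\{1,\dots,l\}$ minimizing $\lambda_j/j^2$. Then

$$\sum_{i=1}^j\lambda_i\ge\frac{\lambda_j}{j^2}\sum_{i=1}^ji^2\ge\frac{j\lambda_j}3 .$$

Apply Proposition 4 to the first $j$ nonconstant eigenfunctions, with $\Lambda=\lambda_j$ and $\alpha\ge1/3$. It gives

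$$\lambda_k\le1.2\cdot10^8\,k^2\frac{\lambda_j}{j^2}\le1.2\cdot10^8\,k^2\frac{\lambda_l}{l^2}.\qquad∎$$

## 4. Theorem A for negative curvature bounds

When $\lambda_l$ is much smaller than $K_-$, the first $l$ eigenfunctions give a small value of $\alpha$. We therefore find $l$ other eigenfunctions to which Proposition 4 applies.

**Proposition 5.** There is a universal $C_1>1$ with the following property. If $\lambda_l<\lambda_\infty$ and $\Lambda=\lambda_l+K_-$, then $\mathbf 1_{(\Lambda,C_1\Lambda]}(L)$ has rank at least $l$.

*Proof.* Rescale so that $\Lambda=1$. Let $\Sigma$ be the sphere $\{\mathcal E(u)=1\}$ in the span of the first $l$ nonconstant eigenfunctions. For $u\in\Sigma$ put $p=|\nabla u|$. By the spectral theorem and Lemma 1,

$$\|p\|=1,\qquad\|Lu\|\le1,\qquad\mathcal E(p)\le1.\tag{7}$$

**An oscillation estimate.** Fix $\beta\in C_c^\infty(0,\infty)$, $\gamma>0$ and $\theta\in\mathbb R$. For $M\ge1$ define

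$$G(s,t)=t\sum_{j\in\mathbb Z}\beta(2^{-j}t)\sin(\gamma M2^{-j}s+\theta)\qquad(s\in\mathbb R,\ t\ge0).$$

In this paragraph $C$ depends only on $\beta$ and $\gamma$. Boundedly many terms are nonzero at each point, so $|G|\le Ct$, $|\partial_sG|\le CM$ and $|\partial_tG|\le C$. Thus $G$ is Lipschitz, $G(u,p)\in W$, and $\mathcal E(G(u,p))\le CM^2$. We claim that

$$\Big|\int G(u,p)\,w\Big|\le\frac CM\big(\|w\|+\mathcal E(w)^{1/2}\big)\qquad(w\in W).\tag{8}$$

By truncation we may assume that $w$ is bounded. Put $\zeta(t)=\beta(t)/t$, $X_j=\{2^{-j}p\in\operatorname{supp}\beta\}$, and

$$q_j=\zeta(2^{-j}p)\cos(\gamma M2^{-j}u+\theta).$$

Then $q_j\in W$ and $|q_j|\le C\mathbf 1_{X_j}$. The chain rule gives

$$\langle\nabla q_j,\nabla u\rangle=-\gamma M\,p\,\beta(2^{-j}p)\sin(\gamma M2^{-j}u+\theta)+R_j,\qquad|R_j|\le C|\nabla p|\mathbf 1_{X_j}.$$

Use $\mathcal E(q_jw,u)=\int q_jw\,Lu$ and sum over $j$. The sets $X_j$ have bounded overlap, so

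$$M\Big|\int G(u,p)\,w\Big|\le C\int\big(|w||\nabla p|+p|\nabla w|+|w||Lu|\big).$$

Together with (7), this proves (8).

**An odd map.** Fix $\chi\in C_c^\infty(1/2,2)$ with $\sum_j\chi(2^{-j}t)^2=1$ for $t>0$. Write $\chi_j=\chi(2^{-j}p)$ and $\omega_j=M2^{-j}u$, and define

$$f_u=p\sum_j\chi_j\sin\omega_j .$$

The map $u\mapsto f_u$ is odd. It is continuous from $\Sigma$ to $L^2$, because $f_u$ is a Lipschitz function of $(u,p)$.

Only adjacent $\chi_j$ overlap, so

$$f_u^2=\frac{p^2}2-\frac{p^2}2\sum_j\chi_j^2\cos2\omega_j+p^2\sum_j\chi_j\chi_{j+1}\Big(\cos\frac{\omega_j}2-\cos\frac{3\omega_j}2\Big).$$

Three applications of (8) with $w=p$ give $\|f_u\|^2\ge\frac12-C/M$. Applying (8) to $f_u$ with $w=\mathbf 1_{[0,1]}(L)f_u$ gives $\|\mathbf 1_{[0,1]}(L)f_u\|\le C/M$. These constants are universal.

Fix a universal $M$ so large that

$$\|f_u\|^2\ge\tfrac14,\qquad\|\mathbf 1_{[0,1]}(L)f_u\|^2\le\tfrac1{16}.$$

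Since $\mathcal E(f_u)\le CM^2$, there is a universal $C_1>1$ with $\|\mathbf 1_{(C_1,\infty)}(L)f_u\|^2\le\frac1{16}$.

Thus $u\mapsto\mathbf 1_{(1,C_1]}(L)f_u$ is a continuous, odd, nowhere vanishing map on an $(l-1)$-sphere. By the Borsuk–Ulam theorem, its target has dimension at least $l$. ∎

**Proof of Theorem A in general.** Assume that $\lambda_l<\lambda_k$, and put $\Lambda=\lambda_l+K_-$. If $\lambda_k\le C_1\Lambda$, we are done.

Otherwise the projection in Proposition 5 has finite rank. Its range therefore contains $l$ orthonormal eigenfunctions with eigenvalues in $(\Lambda,C_1\Lambda]$. Apply Proposition 4 to them, with $(C_1+1)\Lambda$ in place of $\Lambda$. Then $\alpha\ge1/(C_1+1)$, and the theorem follows. ∎

## 5. The sharp constant: Theorem B

The following lemma also supplies the integrability that is automatic on a closed manifold.

**Lemma 6.** Let $0\le v\in W$ satisfy $P_tv\ge e^{-at}v$ for all $t>0$, where $0\le\frac43a<\lambda_\infty$. Then $v^2\in W$ and $\mathcal E(v^2)\le\frac43a\|v^2\|^2$.

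*Proof.* Differentiating at $t=0$ gives $\mathcal E(v,w)\le a\int vw$ for all $0\le w\in W$.

Put $F_n(s)=s\min(s,n)$ and $G_n(s)=\int_0^sF_n'(\tau)^2d\tau$. Both are Lipschitz on $[0,\infty)$. We have $G_n(s)=\frac43s^3$ for $s\le n$, and $G_n(s)=n^2s+\frac13n^3$ for $s\ge n$. Thus $sG_n(s)\le\frac43F_n(s)^2$, and

$$\mathcal E(F_n(v))=\mathcal E(v,G_n(v))\le\tfrac43a\|F_n(v)\|^2.\tag{9}$$

Suppose that $\|F_n(v)\|\to\infty$. The unit vectors $f_n=F_n(v)/\|F_n(v)\|$ then tend to zero a.e., and hence weakly. Choose $a'\in(\frac43a,\lambda_\infty)$. The projection $\mathbf 1_{[0,a')}(L)$ has finite rank, so its values on $f_n$ tend to zero in norm. Hence $\liminf\mathcal E(f_n)\ge a'$, contradicting (9).

By monotone convergence, $v^2\in L^2$ and $F_n(v)\to v^2$ in $L^2$. The lemma follows from (9) and lower semicontinuity of $\mathcal E$. ∎

**Proof of Theorem B.** Write $\lambda=\lambda_k\ge\max(K,0)$, and let $B$ be the middle expression in the theorem. The second inequality follows from

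$$\sqrt{(\lambda-K)(4\lambda-K)}\le(\lambda-K)+\tfrac14(4\lambda-K).$$

Suppose that $\lambda_{k+1}>B$. Since $B\ge2\lambda$, we have $\lambda_k<\lambda_{k+1}$, so $\lambda$ is a positive eigenvalue. Rescale so that $\lambda=1$, and put $c=\frac43(1-K)\ge0$.

The number $B$ is the larger root of

$$s^2-(4+c)s+(4+c).$$

In particular $B\ge2+c$. The smaller root $b$ satisfies $(b-1)(B-1)=1$, so $b>1$. Thus $[b,B]\subset(\lambda_k,\lambda_{k+1})$, and **the spectrum of $L$ does not meet $[b,B]$**.

Let $Lu=u$ with $u\ne0$, and put $f=u^2$ and $g=|\nabla u|^2$. Positivity of $P_t$ and (1) give

$$P_t|u|\ge e^{-t}|u|,\qquad P_t|\nabla u|\ge e^{-(1-K)t}|\nabla u|.$$

Since $\lambda_\infty>2+c$, Lemma 6 applies to both $|u|$ and $|\nabla u|$. We obtain $f,g\in W$ and

$$\mathcal E(g)\le c\|g\|^2.\tag{10}$$

Let $w\in W$ be bounded, and let $u_n$ be the truncation of $u$ at $\pm n$. Test $Lu=u$ against $u_nw$ and let $n\to\infty$, using $u|\nabla u|\in L^2$. This gives $\mathcal E(f,w)=2\int(f-g)w$. Hence $f\in D(L)$ and

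$$g=(1-\tfrac12L)f.\tag{11}$$

In particular, $4\int fg=\mathcal E(f)=2\int f^2-2\int fg$, so

$$\mathcal E(f)=\tfrac43\|f\|^2.\tag{12}$$

Let $\sigma$ be the spectral measure of $f$ with respect to $L$. It has a finite third moment, by (11) and $g\in W$. Relations (10)–(12) say that

$$\int(s-c)(s-2)^2\,d\sigma(s)\le0,\qquad\int\big(s-\tfrac43\big)\,d\sigma(s)=0 .$$

Now use the identity

$$(s-c)(s-2)^2-3c\big(s-\tfrac43\big)=s(s-b)(s-B).$$

It follows that $\int s(s-b)(s-B)\,d\sigma\le0$. The integrand vanishes at $0$ and is strictly positive on the rest of the spectrum. Hence $\sigma$ is concentrated at $0$, which contradicts (12) because $f\ne0$. ∎

## 6. Isoperimetric constants: Theorem C

Let $X$ be a closed connected weighted manifold with nonnegative Bakry–Émery Ricci curvature. Call $\mu^+(A)/\mu(A)$ the *ratio* of $A$. We use two standard facts.

First, the heat flow estimates of Bakry and Ledoux (see [Le] and [BGL]) state that, for every Borel set $A$,

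$$|\nabla P_t\mathbf 1_A|\le\frac1{\sqrt{2t}},\qquad\int|\nabla P_t\mathbf 1_A|\le\mu^+(A),\qquad\|P_t\mathbf 1_A-\mathbf 1_A\|_1\le\sqrt{2t}\,\mu^+(A).\tag{13}$$

Second, let $g\ge0$ be Lipschitz and nonzero. By the coarea inequality, $\{g>0\}$ contains a set of positive measure with ratio at most $\int|\nabla g|\big/\int g$ (see [Liu, Section 2]).

**Proof of Theorem C.** It suffices to prove the bound with $l$ replaced by the index $j\le l$ that minimizes $h_j/j$. We may therefore assume that $h_n\ge h_l/2$ for $n=\lceil l/2\rceil$.

Rescale so that $h_l=1/40$. Choose disjoint sets $A_0,\dots,A_l$ with ratios at most $1/20$, and put

$$v_i=\mu(A_i),\qquad f_i=P_1\mathbf 1_{A_i},\qquad g_i=(f_i-\tfrac12)_+ .$$

Since $\sum_if_i\le1$, the sets $\{f_i>\frac12\}$ are disjoint. By (13), $\|f_i-\mathbf 1_{A_i}\|_1\le v_i/8$. Thus $f_i\ge\frac34$ on at least half of $A_i$, and $\|g_i\|^2\ge v_i/32$.

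**Many $g_i$ have substantial energy.** The coarea inequality for $g_i^2$ gives a subset of $\{f_i>\frac12\}$ with ratio at most $2\mathcal E(g_i)^{1/2}/\|g_i\|$. At most $n$ of these disjoint subsets can have ratio below $h_n$, and $h_n\ge1/80$. Hence at least $l+1-n\ge l/2$ indices satisfy

$$\mathcal E(g_i)\ge c_0v_i,\qquad c_0=10^{-6}.\tag{14}$$

**Each such index produces many sets.** Fix an index satisfying (14) and drop it from the notation. Let $\nu$ be the push-forward of $|\nabla f|^2\mu$ under $f$. It has no atoms, since $\nabla f=0$ a.e. on each level set. By (14), $\nu([\frac12,1])\ge c_0v$.

For an interval $I\subset[\frac12,1]$, put $\eta(s)=|I\cap[0,s]|$. Since $\mu(f>\frac12)\le2v$ and $\|Lf\|\le\sqrt v/e$,

$$\nu(I)=\int\eta(f)\,Lf\le|I|\,\mu(f>\tfrac12)^{1/2}\|Lf\|\le|I|\,v.\tag{15}$$

Divide $[\frac12,1]$ into $m$ equal intervals. By (15), each has $\nu$-mass at most $v/m$. So at least $c_0m/2$ of them have mass at least $c_0v/(2m)$. Since $\int|\nabla f|\le v$, at least $c_0m/4$ of these intervals satisfy both

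$$\nu(I)\ge\frac{c_0v}{2m}\qquad\text{and}\qquad\int_{\{f\in I\}}|\nabla f|\le\frac{4v}{c_0m}.$$

For such an $I$, put $\psi(s)=\operatorname{dist}(s,\mathbb R\setminus I)$. By (15), the part of $I$ where $\psi<c_0/(8m)$ has $\nu$-mass at most $c_0v/(4m)$. As $|\nabla f|\le1$, we get

$$\int\psi(f)\,d\mu\ge\int\psi\,d\nu\ge\frac{c_0^2v}{32m^2},\qquad\int|\nabla\psi(f)|\,d\mu\le\frac{4v}{c_0m}.$$

The coarea inequality gives a subset of $\{f\in\operatorname{int}I\}$ with ratio at most $128m/c_0^3$.

**Counting.** Over all the chosen indices and intervals, we obtain at least $c_0ml/8$ disjoint sets. For $m=\lceil16k/(c_0l)\rceil$ there are at least $2k\ge k+1$ of them. Thus $h_k\le128m/c_0^3\le C(k/l)h_l$. ∎

## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Metric measure spaces with Riemannian Ricci curvature bounded from below*, Duke Math. J. 163 (2014).

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

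[CY] Q.-M. Cheng, H. Yang, *Estimates on eigenvalues of Laplacian*, Math. Ann. 331 (2005).

[F1] K. Funano, *Observable concentration of mm-spaces into spaces with doubling measures*, arXiv preprint, January 2007.

[F2] K. Funano, *Eigenvalues of Laplacian and multi-way isoperimetric constants on weighted Riemannian manifolds*, arXiv:1307.3919.

[F3] K. Funano, *Estimates of eigenvalues of the Laplacian by a reduced number of subsets*, Israel J. Math. 217 (2017); arXiv:1601.07581.

[F4] K. Funano, *A universal inequality for Neumann eigenvalues of the Laplacian on a convex domain in Euclidean space*, arXiv:2305.04398.

[F5] K. Funano, *A note on the distribution of Neumann eigenvalues of the Laplacian on a Euclidean convex domain*, arXiv:2603.16135.

[FS] K. Funano, T. Shioya, *Concentration, Ricci curvature, and eigenvalues of Laplacian*, Geom. Funct. Anal. 23 (2013).

[KLLOT] T. C. Kwok, L. C. Lau, Y. T. Lee, S. Oveis Gharan, L. Trevisan, *Improved Cheeger's inequality: analysis of spectral partitioning algorithms through higher order spectral gap*, STOC 2013.

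[Le] M. Ledoux, *Spectral gap, logarithmic Sobolev constant, and geometric bounds*, Surveys in Differential Geometry IX (2004).

[Li] P. Li, *Eigenvalue estimates on homogeneous manifolds*, Comment. Math. Helv. 55 (1980).

[Liu] S. Liu, *An optimal dimension-free upper bound for eigenvalue ratios*, arXiv:1405.2213.

[LOT] J. R. Lee, S. Oveis Gharan, L. Trevisan, *Multiway spectral partitioning and higher-order Cheeger inequalities*, J. ACM 61 (2014).

[Sa] G. Savaré, *Self-improvement of the Bakry–Émery condition and Wasserstein contraction of the heat flow in RCD(K,∞) metric measure spaces*, Discrete Contin. Dyn. Syst. 34 (2014).

[TZ] Q. Tang, H. Zhang, *Sharp ratios for low-index Neumann eigenvalues on convex domains*, arXiv:2607.05388.
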